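\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amscd}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Cent}{\mathcal C_\infty}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Prep}{Prep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Unlikely intersections for split rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Phi$ act on $(\PP^1)^n$ coordinatewise by non-special rational maps of the same degree with algebraic coefficients. We prove the dynamical Pink--Zilber conjecture of Ghioca and Nguyen for $\Phi$ in two settings: for intersections of periodic subvarieties with non-degenerate subvarieties of any dimension, and for intersections of preperiodic subvarieties with transcendental curves. We deduce a Mordell--Lang theorem for grand orbits of transcendental points.
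\end{abstract}

\maketitle

\section{Introduction}

Fix rational maps $A_1,\dots,A_n$ of the same degree $d\geq2$ with coefficients in $\Qb$, and consider the endomorphism
\[
\Phi\colon(x_1,\dots,x_n)\longmapsto(A_1(x_1),\dots,A_n(x_n))
\]
of $(\PP^1)^n$. We always assume that the $A_i$ are \emph{non-special}: none of them is a Latt\`es map or is conjugate to $z^{\pm d}$ or to a Chebyshev map $\pm T_d$. Subvarieties are closed and irreducible. A subvariety $V$ is \emph{periodic} if $\Phi^{\circ k}(V)=V$ for some $k\geq1$, and \emph{preperiodic} if one of its iterated images is periodic. We write $\Per^{[r]}$ and $\Prep^{[r]}$ for the unions of all periodic and of all preperiodic subvarieties of codimension at least $r$.

Ghioca and Nguyen \cite{GN18} proposed the following counterpart of the Pink--Zilber conjecture. They state it for polynomials and over $\Qb$, but the same wording makes sense for rational maps and complex subvarieties.

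\begin{conjecture}\label{conj}
Let $X\subset(\PP^1)^n$ be a subvariety of dimension $m$.
\begin{enumerate}
\item[(i)] If $X$ lies in no proper periodic subvariety, then $X\cap\Per^{[m+1]}$ is not Zariski dense in $X$.
\item[(ii)] If $X$ lies in no proper preperiodic subvariety, then $X\cap\Prep^{[m+1]}$ is not Zariski dense in $X$.
\end{enumerate}
\end{conjecture}

For hypersurfaces, this is the dynamical Manin--Mumford problem, solved by Ghioca, Nguyen, and Ye \cite{GNY}. For polynomials, Ghioca and Nguyen proved a bounded height theorem \cite{GN16}, and then part (i) for curves without constant coordinates and in codimension at most two \cite{GN18}. Their proofs rest on the explicit description of periodic curves of polynomial maps due to Medvedev and Scanlon \cite{MS}. Bounded height for rational maps is discussed at the end of \cite{GN16}.

Much less is known about part (ii). Preperiodic hypersurfaces include the components of $A^{\circ k}(x_1)=A^{\circ k}(x_2)$, and such a relation forces neither coordinate to have small height. Even the boundedness of the height of its solutions on a fixed curve is conjectural in general (see \cite{DGKNTY}).

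Recently, Pakovich \cite{Pak} bounded the periods of periodic curves of split rational maps. He uses one periodic curve to lift the map to a diagonal map $(F,\dots,F)$, whose periodic curves are parametrized by maps commuting with iterates of $F$, and then applies a finiteness theorem of Beaumont \cite{Be}. In this paper, we bring this construction to bear on Conjecture~\ref{conj}.

Call a subvariety of dimension $m$ \emph{non-degenerate} if its projection to any $m+1$ of the coordinates has dimension $m$. For example, every curve without constant coordinates is non-degenerate, and so is a general complete intersection of very ample divisors.

\begin{theorem}\label{thm:per}
Part {\rm(i)} of Conjecture~\ref{conj} holds for every subvariety defined over $\Qb$ that is non-degenerate or has codimension at most two.
\end{theorem}

This extends the cases treated in \cite{GN18} to rational maps. In the range $2\leq m\leq n-3$, it appears to be new even for polynomials. Our second result concerns part (ii).

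\begin{theorem}\label{thm:prep}
Let $C\subset(\PP^1)^n$ be a complex curve lying in no proper preperiodic subvariety. Assume that no projection of $C$ to three coordinates is contained in a curve defined over $\Qb$. Then the set $C\cap\Prep^{[2]}$ is finite.
\end{theorem}

We know of no earlier result of this kind for $n\geq3$, even for polynomials. For tori, the passage from algebraic to complex subvarieties was carried out by Bombieri, Masser, and Zannier \cite{BMZ08}, using the group structure. Here we study instead the slope of the tangent line along a preperiodic curve. We show that this function has exponentially large degree, while its values at preperiodic points have only linearly large height.

The \emph{grand orbit} of $\alpha$ under $A$ is the set $\mathcal G_A(\alpha)$ of all $x$ such that $A^{\circ k}(x)=A^{\circ l}(\alpha)$ for some $k,l\geq0$. Schmidt \cite{Sch} studied intersections of curves with products of grand orbits as an analogue of the Mordell--Lang problem for groups of finite rank. He treated polynomials and algebraic points that escape at a suitable finite place. Theorem~\ref{thm:prep} solves this problem for transcendental points.

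\begin{corollary}\label{cor:grand}
Let $\alpha_1,\alpha_2\in\C\setminus\Qb$, and let $C\subset\PP^1\times\PP^1$ be a complex curve without constant coordinates. If $C$ contains infinitely many points of $\mathcal G_{A_1}(\alpha_1)\times\mathcal G_{A_2}(\alpha_2)$, then $C$ is $(A_1,A_2)$-preperiodic.
\end{corollary}

We do not prove Conjecture~\ref{conj} in full. In particular, we leave open part (i) for degenerate subvarieties of codimension at least three, and part (ii) for curves defined over $\Qb$.

Section~\ref{sec:prelim} collects the facts about periodic subvarieties, heights, and local symmetries that we use. Theorem~\ref{thm:per} is proved in Section~\ref{sec:per}. In Section~\ref{sec:genus}, we estimate the genus of preperiodic curves. The proofs of Theorem~\ref{thm:prep} and Corollary~\ref{cor:grand} occupy Section~\ref{sec:prep}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Periodic subvarieties and their lifts}

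For $I\subset\{1,\dots,n\}$, let $\pi_I$ be the projection to the coordinates in $I$. A curve is \emph{dominant} if no coordinate is constant on it. The following result goes back to \cite{MS} (see \cite[Lemma~4.2]{BGT}).

\begin{theorem}\label{thm:ms}
For a split map with non-special coordinates, every periodic subvariety is, up to the order of the coordinates, a product of periodic points and dominant periodic curves.
\end{theorem}

Taking preimages, we obtain the same statement with ``preperiodic'' in place of ``periodic''. Hence on every proper preperiodic subvariety there holds a \emph{relation} of the form $x_i=c$ or $(x_i,x_j)\in Z$, where $c$ is a preperiodic point and $Z$ is a dominant preperiodic curve.

If one coordinate of a point on a dominant preperiodic curve is preperiodic, then the orbit of this point is finite. Therefore, preperiodic points are Zariski dense in every $\Phi$-preperiodic subvariety, and all such subvarieties are defined over $\Qb$.

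For a rational map $F$, let $\Cent(F)$ be the semigroup of nonconstant rational maps commuting with some iterate of $F$. The next statement summarizes the construction of \cite[Sections~2--4]{Pak}, which is based on \cite{PakInv}. It involves the class of generalized Latt\`es maps, whose definition we will not need.

\begin{theorem}\label{thm:lift}
{\rm(i)} If $(A_1,\dots,A_s)$ has a dominant periodic curve, then there exist $r\geq1$ and nonconstant rational maps $\theta_1,\dots,\theta_s,F$ such that $F$ is not a generalized Latt\`es map and $\theta_i\circ F=A_i^{\circ r}\circ\theta_i$ for all $i$.

{\rm(ii)} Suppose that $F$ is not a generalized Latt\`es map. Then $F$ is non-special, no iterate of $F$ is a generalized Latt\`es map, and every dominant $(F,F)$-periodic curve is the image of $t\mapsto(U(t),V(t))$ for some $U,V\in\Cent(F)$.
\end{theorem}

Write $i\approx j$ if $(A_i,A_j)$ has a dominant periodic curve. A fiber product of dominant periodic curves over a common coordinate is mapped into itself by an iterate, and so has a periodic component. Thus $\approx$ is an equivalence relation, and each class carries a dominant periodic curve. Applying Theorem~\ref{thm:lift} to each class and passing to a common iterate, we obtain a commutative diagram
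\begin{equation}\label{eq:diagram}
\begin{CD}
(\PP^1)^n @>{\Psi=(F_1,\dots,F_n)}>> (\PP^1)^n\\
@V{\Theta}VV @VV{\Theta}V\\
(\PP^1)^n @>{\Phi^{\circ r}}>> (\PP^1)^n,
\end{CD}
\qquad \Theta=(\theta_1,\dots,\theta_n).
\end{equation}
Here no $F_i$ is a generalized Latt\`es map, and $F_i=F_j$ whenever $(F_i,F_j)$ has a dominant periodic curve. If $V$ is $\Phi$-periodic, then an iterate of $\Psi$ acts on the finite set of components of $\Theta^{-1}(V)$. Hence $V$ is the image of a $\Psi$-periodic subvariety.

\subsection{Centralizers and slopes}

The first assertion below is \cite[Theorem~1.1]{Be}, and the second follows from the theorem of Ritt \cite{Ritt}.

\begin{theorem}\label{thm:beaumont}
Let $F$ be a non-special rational map of degree at least two. Then there are $H_1,\dots,H_q\in\Cent(F)$ such that every element of $\Cent(F)$ has the form $H_\alpha\circ F^{\circ a}$ with $a\geq0$. Every element of degree at least two shares an iterate with $F$.
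\end{theorem}

The \emph{slope} of a dominant curve $Z\subset\PP^1\times\PP^1$ is the number
\[
\lambda(Z)=\deg(y|_Z)/\deg(x|_Z).
\]
It does not change under $(A_i,A_j)$, since $\deg A_i=\deg A_j$.

\begin{lemma}\label{lem:divide}
Suppose that $F$ is not a generalized Latt\`es map. Then there exists $c>0$ such that:
\begin{enumerate}
\item[(i)] if $U,V\in\Cent(F)$ and $\deg V\geq c\deg U$, then $V=W\circ U$ for some $W\in\Cent(F)$;
\item[(ii)] every dominant $(F,F)$-periodic curve of slope at least $c$ is the graph of an element of $\Cent(F)$.
\end{enumerate}
Moreover, for each $M\geq1$, only finitely many dominant $(F,F)$-periodic curves have slope in $[1/M,M]$.
\end{lemma}

\begin{proof}
Each $H_\alpha$ is either invertible in $\Cent(F)$ or shares an iterate with $F$. Hence there is $l$ such that $F^{\circ l}=H'_\alpha\circ H_\alpha$ for all $\alpha$, with $H'_\alpha\in\Cent(F)$. Write $U=H_\alpha\circ F^{\circ a}$ and $V=H_\beta\circ F^{\circ b}$. If $\deg V/\deg U$ is large, then $b-a\geq l$, and
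\[
V=H_\beta\circ F^{\circ(b-a-l)}\circ H'_\alpha\circ U.
\]
This proves (i). The curve parametrized by $(U,V)$ has slope $\deg V/\deg U$, so (ii) follows from (i) and Theorem~\ref{thm:lift}. Finally, this curve depends only on $\alpha$, $\beta$, and $b-a$, and $|b-a|$ is bounded in terms of $M$.
\end{proof}

The map $(\theta_i,\theta_j)$ multiplies slopes by $\deg\theta_j/\deg\theta_i$. Thus diagram \eqref{eq:diagram} yields the following statement.

\begin{corollary}\label{cor:finite}
For each $M\geq1$, only finitely many dominant $(A_i,A_j)$-periodic curves have slope in $[1/M,M]$. \qed
\end{corollary}

\subsection{Heights}

Let $h$ be the absolute logarithmic Weil height on $\PP^1(\Qb)$, and put $h(P)=\sum h(x_i)$ for $P=(x_1,\dots,x_n)$. Let $\hat h_A$ be the canonical height of $A$, and put $\hat h_i=\hat h_{A_i}$. The difference $\hat h_i-h$ is bounded, $\hat h_i\circ A_i=d\hat h_i$, and $\hat h_i$ vanishes exactly at the preperiodic points.

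We use two standard facts. First, let $X$ be defined over $\Qb$, and let $\pi_I$ be generically finite on $X$. Then every coordinate is algebraic over those in $I$. Consequently, there is a proper closed subset $E\subset X$ such that
\begin{equation}\label{eq:compare}
h(P)\ll1+\sum_{i\in I}\hat h_i(x_i),\qquad
\sum_{i=1}^n\deg(x_i|_Y)\ll\sum_{i\in I}\deg(x_i|_Y)
\end{equation}
for all $P\in(X\setminus E)(\Qb)$ and all curves $Y\subset X$ not contained in $E$.

Second, if $Z$ is a dominant $(A_i,A_j)$-preperiodic curve, then
\begin{equation}\label{eq:slope}
\hat h_j(y)=\lambda(Z)\,\hat h_i(x),\qquad (x,y)\in Z(\Qb).
\end{equation}
Indeed, the orbit of $(x,y)$ lies on finitely many curves of slope $\lambda(Z)$, and on each of them $h(y)-\lambda(Z)h(x)=O(1+\sqrt{h(x)})$. It remains to apply this estimate to the $k$th iterate, divide by $d^k$, and let $k\to\infty$.

A sequence in $X(\Qb)$ is \emph{generic} if every proper closed subset of $X$ contains only finitely many of its terms. Every Zariski dense subset of $X(\Qb)$ contains a generic sequence. The following is the dynamical Bogomolov theorem (\cite[Theorem~1.1]{GNY}, see also \cite{MSW}).

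\begin{theorem}\label{thm:bog}
Let $X\subset(\PP^1)^n$ be a subvariety defined over $\Qb$. If $\sum_i\hat h_i(x_i)\to0$ along a generic sequence in $X$, then $X$ is preperiodic.
\end{theorem}

We also need the symmetry of the Arakelov--Zhang pairing.

\begin{theorem}\label{thm:pairing}
Let $u,v$ be nonconstant rational functions on a smooth projective curve $R$, and let $A,B$ be rational maps of degree at least two, all defined over $\Qb$. Let $(p_j)$ and $(q_j)$ be sequences of distinct points of $R(\Qb)$ with $\hat h_A(u(p_j))=0$ and $\hat h_B(v(q_j))=0$. Then both limits below exist, and
\[
\deg u\cdot\lim_{j\to\infty}\hat h_B(v(p_j))=\deg v\cdot\lim_{j\to\infty}\hat h_A(u(q_j)).
\]
\end{theorem}

Indeed, by \cite[Lemme~6.1]{CT}, each side is the arithmetic intersection number of the pullbacks, by $u$ and $v$, of the canonical adelic line bundles of $A$ and $B$. For $R=\PP^1$ and $u=v=z$, see \cite{PST}.

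\subsection{Local symmetries}

Let $\mu_A$ be the measure of maximal entropy of $A$. It has continuous local potentials, its support is the Julia set $J(A)$, and $A^*\mu_A=(\deg A)\mu_A$. We use the theorem of Levin \cite{Lev} in the form given in \cite[Corollary~2.4]{DFG}.

\begin{theorem}\label{thm:levin}
Let $A$ be non-special, let $D$ be a domain meeting $J(A)$, and let $M\geq1$. Then there are only finitely many holomorphic maps $\sigma\colon D\to\PP^1$ such that $\sigma^*\mu_A=a\,\mu_A|_D$ for some $a\in[1/M,M]$.
\end{theorem}

The same holds for maps satisfying $\sigma^*\mu_B=a\,\mu_A|_D$, where $B$ is another non-special map. To see this, fix one such map $\sigma_0$, shrink $D$ to a disc meeting $J(A)$ on which $\sigma_0$ is univalent, and apply the theorem to $B$ and the maps $\sigma\circ\sigma_0^{-1}$.

\section{Proof of Theorem~\ref{thm:per}}\label{sec:per}

As in \cite{GN18}, and in \cite{BMZ99} for tori, we combine a bound for heights with a Bogomolov-type theorem. The main task is to choose $m+1$ coordinates that have small height and satisfy no preperiodic relation on $X$. We do this with the help of diagram \eqref{eq:diagram}.

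Let $X$ be non-degenerate and not contained in a proper periodic subvariety. Assume that $X\cap\Per^{[m+1]}$ is Zariski dense. Choose a generic sequence $P_\nu=(x_1^\nu,\dots,x_n^\nu)$ of algebraic points in this set. Then $P_\nu=\Theta(Q_\nu)$, where $Q_\nu=(t_1^\nu,\dots,t_n^\nu)$ lies on a $\Psi$-periodic subvariety $W_\nu$ of codimension at least $m+1$. Since $\Theta$ maps periodic subvarieties to periodic subvarieties,
\begin{equation}\label{eq:star}
\text{no proper $\Psi$-periodic subvariety contains infinitely many $Q_\nu$.}
\end{equation}
We may assume that the decompositions of the $W_\nu$ given by Theorem~\ref{thm:ms} correspond to one partition of the coordinates.

Write $i\to j$ if $F_i=F_j$ and, for all large $\nu$,
\[
t_j^\nu=V_\nu(t_i^\nu),\qquad V_\nu\in\Cent(F_i),\qquad \deg V_\nu\to\infty.
\]
The case $i=j$ is allowed, and the relation $\to$ is transitive. After passing to a subsequence finitely many times, we may assume that $i\to j$ holds as soon as it holds along some subsequence.

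Put $\Pi=\{i:i\to i\}$. If $i\in\Pi$, then $t_i^\nu$ is periodic for large $\nu$, because $V_\nu$ shares an iterate with $F_i$. Conversely, if $t_i^\nu$ is periodic for infinitely many $\nu$, then $i\in\Pi$. Finally, write $i\sim i'$ if $i=i'$, or if infinitely many of the points $(t_i^\nu,t_{i'}^\nu)$ lie on one dominant preperiodic curve.

\begin{lemma}\label{lem:arrows}
{\rm(a)} Let $i\neq j$. If $(t_i^\nu,t_j^\nu)$ lies on a dominant periodic curve for all large $\nu$, then $i\to j$ or $j\to i$. This applies, in particular, if $l\to i$ and $l\to j$ for some $l$.

{\rm(b)} Let $i\to j$. If $i\in\Pi$, or if $t_i^\nu$ takes one preperiodic value infinitely often, then $j\in\Pi$.

{\rm(c)} If $i\sim i'$ and $i\to j$, then $i'\to j$.
\end{lemma}

\begin{proof}
(a) By \eqref{eq:star} and the last assertion of Lemma~\ref{lem:divide}, the slopes of these curves tend to $\infty$ or to $0$ along a subsequence. By Lemma~\ref{lem:divide}(ii), the curves are then graphs of elements of $\Cent(F_i)$ whose degrees tend to infinity. The second assertion holds because any two elements of $\Cent(F_i)$ parametrize a periodic curve.

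(b) We have $V_\nu=H_\alpha\circ F_i^{\circ b}$ with $b\to\infty$, and elements of $\Cent(F_i)$ map periodic points to periodic points.

(c) Let $i\neq i'$, and put $F=F_i=F_{i'}$. Some iterate $(F,F)^{\circ k}$ maps the curve in question to a periodic curve, parametrized by $U,U'\in\Cent(F)$. By Lemma~\ref{lem:divide}(i), a high iterate of $F$ can be written both as $W\circ U$ and as $W'\circ U'$, with $W,W'\in\Cent(F)$. Hence
\[
W\circ F^{\circ k}(t_i^\nu)=W'\circ F^{\circ k}(t_{i'}^\nu)
\]
for infinitely many $\nu$. By the same lemma, $V_\nu=V'_\nu\circ W\circ F^{\circ k}$ for large $\nu$, with $V'_\nu\in\Cent(F)$. Thus $t_j^\nu=V'_\nu\circ W'\circ F^{\circ k}(t_{i'}^\nu)$ for infinitely many $\nu$.
\end{proof}

Let $T$ be the set of $j$ such that $i\to j$ for some $i$. The coordinates that are constant on $W_\nu$ belong to $\Pi\subset T$. By (a), at most one coordinate of each curve factor of $W_\nu$ lies outside $T$. Therefore
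\[
|T|\geq n-\dim W_\nu\geq m+1.
\]

For $j\in\Pi$, put $s(j)=j$. If $j\in T\setminus\Pi$, then by (b) every $i$ with $i\to j$ lies outside $\Pi$, where $\to$ is a strict partial order. So we can choose $s(j)$ with $s(j)\to j$ in such a way that no $i$ satisfies $s(j)\to i\to j$. Put $I=s(T)$.

\begin{lemma}\label{lem:I}
We have $|I|\geq m+1$, and $\pi_I(X)$ lies in no proper preperiodic subvariety.
\end{lemma}

\begin{proof}
Suppose that $s(j)\sim s(j')$ for distinct $j,j'\in T$. By (c), we have $s(j)\to j'$ and $s(j')\to j$. By (b), either both of $j,j'$ belong to $\Pi$, or neither does.

In the first case, infinitely many of the periodic points $(t_j^\nu,t_{j'}^\nu)$ lie on one preperiodic curve. They then lie on the finitely many periodic curves in its orbit, contrary to \eqref{eq:star}. In the second case, (a) allows us to assume that $j\to j'$. Then $s(j')\to j\to j'$, contrary to the choice of $s(j')$. In particular, $s$ is injective, and $|I|\geq m+1$.

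Suppose next that $t_{s(j)}^\nu$ takes one preperiodic value infinitely often. Then $j\in\Pi$ by (b). Thus $s(j)=j$ and this value is periodic, again contrary to \eqref{eq:star}.

The preimage under $\Theta$ of a preperiodic hypersurface is a finite union of preperiodic hypersurfaces. Hence a relation on $\pi_I(X)$ would produce one of the two situations just excluded.
\end{proof}

Let $i=s(j)\in I$. If $j\in\Pi$, then $\hat h_i(x_i^\nu)=0$ for large $\nu$. Otherwise, $(x_i^\nu,x_j^\nu)$ lies on the image of the graph of $V_\nu$ under $(\theta_i,\theta_j)$, which is a periodic curve whose slope tends to infinity. By \eqref{eq:slope}, it follows that
\[
\eta_\nu:=\sum_{i\in I}\hat h_i(x_i^\nu)=o\bigl(1+h(P_\nu)\bigr).
\]
Since $X$ is non-degenerate, $\pi_I$ is generically finite on $X$, and \eqref{eq:compare} gives $h(P_\nu)\ll1+\eta_\nu$ for large $\nu$. Hence $\eta_\nu\to0$, and $\pi_I(X)$ is preperiodic by Theorem~\ref{thm:bog}. As $\dim\pi_I(X)=m<|I|$, this contradicts Lemma~\ref{lem:I}.

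It remains to consider a degenerate $X$ of codimension at most two. In this case $n=m+2$ and, after reordering the coordinates, $X=X'\times\PP^1$. The variety $X'$ has dimension $m-1$ and codimension two, and it lies in no proper periodic subvariety. The projection to the first $n-1$ coordinates maps $\Per^{[m+1]}$ into $\Per^{[m]}$. So the assertion follows by induction on $m$, the case $m=0$ being trivial. \qed

\section{Preperiodic curves in $\PP^1\times\PP^1$}\label{sec:genus}

By the genus of a curve we mean the genus of its normalization. Lower bounds for the genus of components of fiber products of rational maps were obtained in \cite{PakTame} under a tameness assumption. For preperiodic curves, we use Levin's theorem instead. The idea of applying it to univalent branches comes from \cite{DFG}, and the Riemann--Hurwitz formula here takes the place of the Ahlfors islands theorem used there.

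\begin{proposition}\label{prop:genus}
For all $M\geq1$ and $g_0\geq0$, only finitely many dominant $(A_1,A_2)$-preperiodic curves have slope in $[1/M,M]$ and genus at most $g_0$.
\end{proposition}

\begin{proof}
Let $Z$ be such a curve, and let $R$ be its normalization. We claim that
\begin{equation}\label{eq:measure}
y^*\mu_{A_2}=\lambda(Z)\,x^*\mu_{A_1}\quad\text{on }R.
\end{equation}
Suppose first that $Z$ has period $r$, and let $B$ be the induced self-map of $R$. The two sides of \eqref{eq:measure} have equal mass, so their difference is $dd^cu$ for a continuous function $u$. Both sides are multiplied by $d^r$ under $B^*$. Hence $u\circ B-d^ru$ is constant. Since $u\circ B$ and $u$ have the same oscillation, $u$ is constant. The preperiodic case follows by pulling back.

Fix $4g_0+5$ pairwise disjoint discs meeting $J(A_1)$. Let $\delta$ be the degree of $x$ on $R$. The total ramification of $x$ is at most $2g_0-2+2\delta\leq(2g_0+2)\delta$. On the other hand, a component of the preimage of a disc on which $x$ has degree $e\geq2$ carries ramification at least $e-1\geq e/2$. Thus a disc over which there is no component of degree one accounts for ramification at least $\delta/2$.

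It follows that $Z$ contains the graph of a holomorphic map $\sigma$ defined on one of our discs. By \eqref{eq:measure}, we have $\sigma^*\mu_{A_2}=\lambda(Z)\mu_{A_1}$. Theorem~\ref{thm:levin} leaves finitely many possibilities for $\sigma$, and $\sigma$ determines $Z$.
\end{proof}

The \emph{level} of a preperiodic curve $Z$ is the least $k\geq0$ such that $(A_1,A_2)^{\circ k}(Z)$ is periodic. By Corollary~\ref{cor:finite}, there are finitely many dominant curves of a given level with slope in $[1/M,M]$.

\begin{corollary}\label{cor:genus}
For each $M\geq1$, there exist $K\geq1$ and $c>0$ with the following property. Let $(x,y)$ map a compact Riemann surface $R$ onto a dominant preperiodic curve $Z$ of level $k\geq K$ and slope in $[1/M,M]$. Then
\[
2g(R)-2\geq c\,d^k\deg x.
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:genus}, we can choose $K$ so that all curves of level $K$ with slope in $[1/M,M]$ have genus at least two. The curve $Z^*=(A_1,A_2)^{\circ(k-K)}(Z)$ is one of these finitely many curves. The induced map from $R$ to the normalization of $Z^*$ has degree $d^{k-K}\deg x/\deg(x|_{Z^*})$, and the Riemann--Hurwitz formula gives the assertion.
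\end{proof}

\section{Intersections with preperiodic subvarieties}\label{sec:prep}

We deduce Theorem~\ref{thm:prep} from the following statement about varieties over $\Qb$. By a divisor we mean a subvariety of codimension one.

\begin{theorem}\label{thm:divisors}
Let $X\subset(\PP^1)^n$ be a subvariety defined over $\Qb$ and lying in no proper preperiodic subvariety. Assume that the projection of $X$ to any three coordinates has dimension at least two. Then only finitely many divisors in $X$ are contained in preperiodic subvarieties of codimension at least two.
\end{theorem}

\begin{proof}
Assume that there is a sequence $Y_\nu$ of distinct such divisors. Every infinite subsequence has Zariski dense union, and we pass to subsequences freely. All implied constants are independent of $\nu$.

\smallskip
\noindent\emph{Step 1: reduction to a surface.}
By Theorem~\ref{thm:ms}, we may assume that $\pi_I(Y_\nu)\subset V_\nu$, where $I$ is fixed, $|I|\leq4$, and $V_\nu\subset(\PP^1)^I$ is preperiodic of codimension two. We may also assume that, if $|I|=4$, then $V_\nu=Z_\nu\times Z'_\nu$ is a product of two dominant curves in $\PP^1\times\PP^1$.

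All but finitely many $Y_\nu$ meet the open subset of $X$ on which the fibers of $\pi_I$ have the generic dimension. Their images therefore have codimension at most one in $\pi_I(X)$. The codimension is exactly one, since $\pi_I(X)\not\subset V_\nu$. These images have dense union, so we may replace $X$ by $\pi_I(X)$ and assume that $n=|I|$.

We have $1\leq\dim X\leq n-1$. If $\dim X=n-1$, then $Y_\nu=V_\nu$. In this case preperiodic points are dense in $X$, and $X$ is preperiodic by Theorem~\ref{thm:bog}, a contradiction. By the hypothesis on projections, the only remaining case is
\[
n=4,\qquad \dim X=2,\qquad Y_\nu\subset Z_\nu\times Z'_\nu.
\]
Since no relation holds on $X$, we may assume that the $Z_\nu$ are pairwise distinct, and likewise the $Z'_\nu$. Applying Theorem~\ref{thm:bog} to the projections of $X$, we also see that
\begin{equation}\label{eq:three}
\begin{gathered}
\text{there is no generic sequence in $X$ along which}\\
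\text{three of the four heights $\hat h_i(x_i)$ tend to zero.}
\end{gathered}
\end{equation}

\smallskip
\noindent\emph{Step 2: both projections are generically finite.}
Suppose that $\dim\pi_{12}(X)\leq1$. As $\pi_{12}(X)\not\subset Z_\nu$, the set $\pi_{12}(X)$ is a curve and $\pi_{12}(Y_\nu)$ is a point. Hence the $Y_\nu$ have bounded degree, and so do the curves $Z'_\nu=\pi_{34}(Y_\nu)$. The latter then have bounded genus, and their slopes are bounded away from $0$ and $\infty$. This contradicts Proposition~\ref{prop:genus}. The same argument applies to $\pi_{34}$.

Fix a proper closed subset $E\subset X$ outside which $X$ is smooth, the four coordinates are finite, both projections are \'etale, and \eqref{eq:compare} holds for both. We may assume that $Y_\nu\not\subset E$. Then $Y_\nu$ maps onto $Z_\nu$ and onto $Z'_\nu$. It is defined over $\Qb$, being a component of $X\cap\pi_{12}^{-1}(Z_\nu)$.

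\smallskip
\noindent\emph{Step 3: the slopes are bounded.}
Suppose that $\lambda(Z_\nu)\to\infty$ along a subsequence. The curve $Y_\nu\setminus E$ contains infinitely many points at which $x_3$, and hence $x_4$, is preperiodic. By \eqref{eq:compare}, these points have uniformly bounded height. By \eqref{eq:slope}, they satisfy $\hat h_1(x_1)\ll1/\lambda(Z_\nu)$. Choosing a generic sequence among them, we contradict \eqref{eq:three}. By symmetry, the slopes of all $Z_\nu$ and $Z'_\nu$ lie in some interval $[1/M,M]$.

Let $k=k_\nu$ and $l=l_\nu$ be the levels of $Z_\nu$ and $Z'_\nu$. Both tend to infinity, and we may assume that $k\geq l$. By Corollary~\ref{cor:finite}, we may also assume that the periodic curves
\[
Z=(A_1,A_2)^{\circ k}(Z_\nu),\qquad Z'=(A_3,A_4)^{\circ l}(Z'_\nu)
\]
do not depend on $\nu$. Let $R_\nu$ be the normalization of $Y_\nu$, and let $\delta$ be the degree of $x_1$ on $R_\nu$. By \eqref{eq:compare} and Corollary~\ref{cor:genus}, for large $\nu$ we have
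\begin{equation}\label{eq:g}
\deg x_i\ll\delta\quad(1\leq i\leq4),\qquad 2g(R_\nu)-2\gg d^k\delta.
\end{equation}

\smallskip
\noindent\emph{Step 4: there are few singular branches.}
For $p\in R_\nu$, let $r_i(p)$ be the local degree of $x_i$ at $p$, and put $e(p)=\min(r_1(p),r_2(p))$. We claim that
\begin{equation}\label{eq:cusps}
\sum_{p\in R_\nu}(e(p)-1)\ll\delta.
\end{equation}
Let $S$ be the set of points of $X\setminus E$ that are images of points $p\in R_\nu$ with $e(p)\geq2$, for some $\nu$. At such a point, $Y_\nu$ has a singular branch. Since both projections are \'etale there, $Z_\nu$ has a singular branch at $(x_1,x_2)$, and $Z'_\nu$ has one at $(x_3,x_4)$.

Either $(A_1,A_2)^{\circ k}$ is ramified at $(x_1,x_2)$, or it maps this point to a singular point of $Z$. Thus there is a finite set $\Sigma\subset\PP^1(\Qb)$, independent of $\nu$, such that $x_i$ lies in the backward $A_i$-orbit of $\Sigma$ for $i=1$ or $i=2$. For every $\varepsilon>0$, this backward orbit has only finitely many points of canonical height greater than $\varepsilon$. Moreover, along a generic sequence each coordinate takes each value only finitely often. In view of \eqref{eq:slope} and Step~3, it follows that $\hat h_1(x_1)$ and $\hat h_2(x_2)$ tend to zero along any generic sequence contained in $S$. The same holds for $\hat h_3(x_3)$ and $\hat h_4(x_4)$. By \eqref{eq:three}, the set $S$ is not Zariski dense.

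Hence $\pi_{12}(S\cup E)$ is contained in a fixed, possibly reducible, curve $\Gamma$. For large $\nu$, we have $Z_\nu\not\subset\Gamma$, and the pullback of $\Gamma$ to $R_\nu$ is a divisor of degree $\ll\delta$. It has multiplicity at least $e(p)$ at every $p$ with $e(p)\geq2$. This proves \eqref{eq:cusps}.

\smallskip
\noindent\emph{Step 5: the slope of the tangent line has large degree.}
Consider the rational function
\[
w=dx_2/dx_1
\]
on $R_\nu$. If $x_1$ and $x_2$ are finite at $p$, then $w$ has order $r_2(p)-r_1(p)$ there. If $x_1$ is finite and $x_2$ is infinite, then $w$ has a pole of order $r_1(p)+r_2(p)$. In both cases, $r_1(p)-1$ does not exceed the sum of $e(p)-1$ and the order of the pole of $w$ at $p$, the latter being zero if there is no pole. The poles of $x_1$ contribute at most $\delta$ to $\sum(r_1(p)-1)$. By the Riemann--Hurwitz formula,
\[
2g(R_\nu)-2+2\delta=\sum_p(r_1(p)-1)\leq\delta+\sum_p(e(p)-1)+\deg w.
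\]
Together with \eqref{eq:g} and \eqref{eq:cusps}, this gives, for large $\nu$,
\begin{equation}\label{eq:degw}
\deg w\gg d^k\delta.
\end{equation}

\smallskip
\noindent\emph{Step 6: its values have small height.}
Let $w_0$ be the function $dy/dx$ on $Z$. By the chain rule,
\[
w=w_0\bigl(A_1^{\circ k}(x_1),A_2^{\circ k}(x_2)\bigr)\,
\prod_{j=0}^{k-1}\frac{A_1'(A_1^{\circ j}(x_1))}{A_2'(A_2^{\circ j}(x_2))}.
\]
If $x_1(p)$ is preperiodic, then so is $x_2(p)$, and all arguments on the right have bounded height. Hence
\begin{equation}\label{eq:hw}
h(w(p))\ll k
\end{equation}
for all but finitely many $p\in R_\nu$ with $x_1(p)$ preperiodic.

In the same way, the function $w^*=dx_4/dx_3$ satisfies $h(w^*(p))\ll l\leq k$ for all but finitely many $p$ with $x_3(p)$ preperiodic. On $X\setminus E$, we have
\[
dx_1=a_1\,dx_3+b_1\,dx_4,\qquad dx_2=a_2\,dx_3+b_2\,dx_4,
\]
where $a_1,b_1,a_2,b_2$ are regular functions that do not depend on $\nu$. Thus
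\[
w=\frac{a_2+b_2w^*}{a_1+b_1w^*}
\]
on $R_\nu$. By \eqref{eq:compare}, the points of $Y_\nu\setminus E$ with $x_3$ preperiodic have uniformly bounded height, and so do the values of $a_1,b_1,a_2,b_2$ at them. Therefore, \eqref{eq:hw} also holds for all but finitely many $p$ with $x_3(p)$ preperiodic.

Now take a sequence of distinct points $q_j\in R_\nu$ at which $w$ is a root of unity. For $i=1$ and $i=3$, apply Theorem~\ref{thm:pairing} with $u=x_i$, $A=A_i$, $v=w$, and $B=z^2$. By \eqref{eq:g}, \eqref{eq:degw}, and \eqref{eq:hw}, we obtain
\[
\lim_{j\to\infty}\hat h_i(x_i(q_j))\ll\frac{k\deg x_i}{\deg w}\ll k\,d^{-k}.
\]
By \eqref{eq:slope} and Step~3, the same bound holds for $i=2$ and $i=4$. So each $Y_\nu$ with $\nu$ large contains infinitely many points at which all four canonical heights are $\ll k_\nu d^{-k_\nu}$. Since $k_\nu\to\infty$, this contradicts \eqref{eq:three}.
\end{proof}

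\begin{proof}[Proof of Theorem~\ref{thm:prep}]
Let $X$ be the smallest subvariety defined over $\Qb$ that contains $C$. It satisfies the hypotheses of Theorem~\ref{thm:divisors}. Choose a variety $B$ over $\Qb$ whose function field $L\subset\C$ is a field of definition of $C$. Let $\mathcal X\subset B\times(\PP^1)^n$ be the closure of $C$, regarded as a curve over $L$. The projection $\mathcal X\to X$ is dominant.

Let $P\in C\cap V$, where $V$ is preperiodic of codimension at least two. Since $C\cap V$ is finite, $P$ is algebraic over $L$. Hence its closure is a divisor $\mathcal Y_P\subset\mathcal X$, and each divisor arises from only finitely many $P$. The closure $Y_P$ of the image of $\mathcal Y_P$ in $X$ lies in $V$, so $Y_P\neq X$.

All but finitely many divisors in $\mathcal X$ meet the open set on which the fibers of $\mathcal X\to X$ have the generic dimension. For these, $Y_P$ is a divisor in $X$. If there were infinitely many points $P$, then the union of the $\mathcal Y_P$ would be dense in $\mathcal X$, and there would be infinitely many distinct divisors $Y_P$. This contradicts Theorem~\ref{thm:divisors}.
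\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grand}]
Every component of the curve $A^{\circ k}(x)=A^{\circ l}(y)$ is dominant and $(A,A)$-preperiodic, because a high iterate of $(A,A)$ maps it onto the graph of an iterate of $A$ or its transpose. Hence, for $\Phi=(A_1,A_2,A_1,A_2)$, the curve $C\times\{(\alpha_1,\alpha_2)\}$ has infinite intersection with $\Prep^{[2]}$.

Any three coordinates on this curve include one that is nonconstant and one that is a transcendental constant. By Theorem~\ref{thm:prep}, some relation holds on the curve. The $\alpha_i$ are not preperiodic, and a relation cannot link a constant coordinate with a nonconstant one. So either $C$ is preperiodic, or $(\alpha_1,\alpha_2)$ lies on a dominant preperiodic curve.

In the second case, for each of the given points $(x_1,x_2)\in C$, the point $(x_1,x_2,\alpha_1,\alpha_2)$ lies on a fiber product of three dominant preperiodic curves. The components of this fiber product are preperiodic curves. Thus, for $\Phi=(A_1,A_2,A_1)$, the curve $C\times\{\alpha_1\}$ has infinite intersection with $\Prep^{[2]}$. Applying Theorem~\ref{thm:prep} once more, we conclude that $C$ is preperiodic.
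\end{proof}

\begin{example}
Let $A$ be a non-special rational map with algebraic coefficients, and let $\tau$ be a transcendental number. Consider the line
\[
z\longmapsto(z,\ z+\tau,\ z+2\tau,\ z+3\tau).
\]
None of its projections to two coordinates is defined over $\Qb$, so it satisfies the hypotheses of Theorem~\ref{thm:prep}. Consequently, there are only finitely many $z\in\C$ for which the system
\[
A^{\circ k}(z)=A^{\circ l}(z+\tau),\qquad
A^{\circ k'}(z+2\tau)=A^{\circ l'}(z+3\tau)
\]
holds with some $k,l,k',l'\geq0$.
\end{example}

\end{document}
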